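\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, hyperref, a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Monopoles and injectivity radius]{Monopole Floer homology, injectivity radius and a local Milnor--Wood theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed three-manifold which looks like $\HH^2\times\R$ on large embedded balls, with a consistently oriented vertical direction, carries a taut foliation and hence is not an $L$-space. The constants do not depend on the volume. We give two applications to hyperbolic manifolds. The first is a partial converse to the spectral criterion of Lin and Lipnowski: when the injectivity radius is large, an almost harmonic $1$-form of pinched length rules out being an $L$-space. The second is an infinite family of hyperbolic $L$-spaces all of whose finite covers of large injectivity radius carry taut foliations.
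\end{abstract}
\maketitle

A rational homology three-sphere is an \emph{$L$-space} when its reduced monopole Floer homology \cite{KM} vanishes. We use $\Z/2\Z$ coefficients, and by \cite{KLT} we may equally well use Heegaard Floer homology. For hyperbolic manifolds one would like to read this property from the geometry. Lin and Lipnowski found a geometric reason for vanishing: if the first eigenvalue on coexact $1$-forms satisfies $\lambda_1^*>2$, then the manifold is an $L$-space \cite{LL1}. They verified this inequality for the Seifert--Weber dodecahedral space in \cite{LL2}.

This paper is about geometric reasons for \emph{non-vanishing}. A small eigenvalue is not enough, because $\lambda_1^*$ tends to zero along the Dehn fillings of a cusped manifold \cite{DM}, and infinitely many of these can be $L$-spaces. We show that the conclusion changes when the manifold is thick and the form stays away from zero.

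\begin{thm}\label{forms}
For every $K\geq 1$ there is $\delta>0$ with the following property. Let $Y$ be a closed oriented hyperbolic three-manifold of injectivity radius at least $1/\delta$, and suppose that $Y$ carries a smooth $1$-form $\alpha$ such that, at every point,
\[
1\leq|\alpha|\leq K\qquad\text{and}\qquad |d\alpha|+|d^*\alpha|\leq\delta .
\]
Then $Y$ admits a coorientable taut foliation. In particular, $Y$ is not an $L$-space.
\end{thm}

For example, $\alpha$ may be an eigenform $\ast d\alpha=\lambda\alpha$ with $\max|\alpha|\leq K\min|\alpha|$ and $|\lambda|\leq\delta/K$. When $d\alpha=0$, the manifold fibers over the circle \cite{Tis}. The point of the theorem is that $\delta$ is independent of the volume, so that $\alpha$ need not be close to any closed form.

It seems natural to expect that a large injectivity radius alone prevents a hyperbolic manifold from being an $L$-space. Homology cannot be the reason, as there are rational homology spheres of arbitrarily large injectivity radius \cite{CD, BE}. Our second result confirms the expectation for the covers of certain $L$-spaces.

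\begin{thm}\label{covers}
There are infinitely many closed hyperbolic $L$-spaces $Y$ such that every finite cover of $Y$ with sufficiently large injectivity radius admits a coorientable taut foliation. In particular, only finitely many principal congruence covers of such a $Y$ are $L$-spaces.
\end{thm}

These foliations are not pulled back from $Y$, which has none. When a cover has $b_1>0$ a taut foliation is provided by \cite{Gab}, but the experiments in \cite{CD} indicate that congruence covers are very often rational homology spheres. Our proof uses no information about Betti numbers.

We fall short of the general expectation. A manifold of large injectivity radius always has small eigenvalues on $1$-forms, because $0$ lies in the spectrum of $\HH^3$ \cite{Don}, but we do not know how to remove the zeros of the eigenforms. We also do not exhibit a rational homology sphere satisfying the hypothesis of Theorem \ref{forms}.

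\medskip

Both theorems come from a single local statement. Let $X=\HH^2\times\R$, with product metric $g_X$ and vertical coordinate $t$. Let $\omega_X$ be the area form of $\HH^2$, orient $X$ by $dt\wedge\omega_X$, and let $B(r)$ be the closed ball of radius $r$ about a base point $o$. Consider an oriented three-manifold $Y$ with a metric $g$ and a $1$-form $\alpha$. An \emph{$\eps$-chart centered at $y$} is an orientation-preserving immersion $\phi:B(1/\eps)\to Y$ with $\phi(o)=y$ such that
\[
\|\phi^*g-g_X\|_{C^m}\leq\eps\quad\text{and}\quad\|\phi^*\alpha-dt\|_{C^m}\leq\eps\qquad\text{for all } m\leq 1/\eps .
\]
We call $(Y,g,\alpha)$ an \emph{$\eps$-product} if every point is the center of an \emph{injective} $\eps$-chart.

\begin{thm}\label{local}
There is a universal constant $\eps_0>0$ such that every closed $\eps_0$-product admits a coorientable taut foliation, and is not an $L$-space.
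\end{thm}

Our foliations are of class $C^0$. They are obtained from a pair of contact structures, whose construction is the main work of the paper.

\begin{claim}\label{pair}
If $\eps$ is small enough, every closed $\eps$-product carries $1$-forms $\alpha_\pm$ and a closed $2$-form $\omega$ such that
\[
\alpha_+\wedge d\alpha_+>0,\qquad\alpha_-\wedge d\alpha_-<0,\qquad\alpha_\pm\wedge\omega>0 .
\]
\end{claim}

\begin{proof}[Proof of Theorem \ref{local}]
As in \cite{ET}, for small $\kappa>0$ the form $\omega+\kappa\, d(u\alpha_+)$ is symplectic on $[-1,1]_u\times Y$ and weakly fills the contact structures $\ker\alpha_\pm$ on the two boundary components. Both are therefore tight. The vector field $v$ defined by $\iota_v\mathrm{vol}=\omega$ preserves volume and is transverse to both.

The Main Theorem of \cite{Mas} states that a vector field on a closed three-manifold which is transverse to a positive and a negative contact structure, one of them tight, is transverse to a $C^0$-foliation without sphere leaves. This foliation is taut when the vector field preserves volume. Finally, an $L$-space has no coorientable taut foliation, by \cite{KMOS} together with \cite{Bow, KR}.
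\end{proof}

For circle bundles, Theorem \ref{local} is a weak form of the theorem of Milnor and Wood \cite{Mil, Woo}, by which a horizontal foliation exists when the Euler number is small compared to the genus. Its contact version is in \cite{Gir}. The closest results for other manifolds assert that taut foliations persist under Dehn fillings near a given slope: see Roberts \cite{Rob}, Kalelkar--Roberts \cite{KaR} and Massoni \cite{Mas}. There the size of the allowed perturbation depends on the manifold, and for planar fibers the statement fails \cite{MZ}. Coarse analogues of fibrations have also been studied through quasimorphisms \cite{Cal, CL}, where they lead to pseudo-Anosov flows.

The proof of Claim \ref{pair} starts from the perturbation $dt+\sigma\,\mathrm{Re}(e^{it}dz)$ of the product foliation of the three-torus \cite{ET}. We use three observations to carry it over to $Y$.
\begin{enumerate}
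\item On the Poincar\'e disk, $dz$ is square integrable and decays exponentially. Cutting it off at a large radius $R$ gives a compactly supported wave packet, with an error which is exponentially small in $L^2$.
\item The error is not small in $L^1$, so the errors of many packets could add up. With random signs they cancel, and so do the interactions between different packets after averaging along the leaves.
\item Near a given point, the probability of failure is doubly exponentially small in $R$. The Lov\'asz local lemma then gives signs which work everywhere at once, whatever the volume.
\end{enumerate}
Producing a definite second-order effect by oscillation is the basic idea of convex integration, and superposing localized holomorphic objects over a net is familiar from Donaldson's work \cite{Dnl}.

\medskip

\textit{Plan of the paper.} In \S\ref{model} we introduce the wave packets and the averaging operator on $X$, and in \S\ref{random} we estimate random superpositions. We prove Claim \ref{pair} in \S\ref{proofclaim}. Theorem \ref{forms} is deduced in \S\ref{harmonic}, and Theorem \ref{covers} in \S\ref{fillings}.

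\section{The geometry of $\HH^2\times\R$}\label{model}

\subsection{The contact condition}
Let $G=\mathrm{PSL}_2(\R)\times\R$ be the group of orientation-preserving isometries of $X$ which preserve $dt$. A \emph{horizontal} form on $X$ is a family of forms on $\HH^2$ depending on $t$. We write $d_h$ for the exterior derivative along $\HH^2$ and a dot for $\partial_t$, and we identify horizontal $2$-forms with functions by dividing by $\omega_X$. For a horizontal $1$-form $\eta$ we have $d\eta=d_h\eta+dt\wedge\dot\eta$, so that
\begin{equation}\label{contact}
(dt+\eta)\wedge d(dt+\eta)=dt\wedge\left(d_h\eta+\dot\eta\wedge\eta\right).
\end{equation}
In \S\S\ref{model}--\ref{proofclaim}, $R\geq100$ is a large parameter, and $C,c$ denote positive absolute constants which may change from line to line.

\subsection{A wave packet}
Let $z=x+iy$ be the coordinate on the Poincar\'e disk, with $o=(0,0)$, and let $r$ be the hyperbolic distance from $z=0$. Fix smooth functions $\rho,\chi:\R\to[0,1]$ such that $\rho=1$ on $[-2,2]$ and $\rho=0$ outside $[-3,3]$, while $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. Define
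\[
a_0=\rho(t)\,\chi(r-R)\,\mathrm{Re}(e^{it}dz).
\]

\begin{lem}\label{packet}
The form $a_0$ is supported in $\{r\leq R,\ |t|\leq3\}$, and has the following properties.
\begin{enumerate}
\item[(a)] $\dot a_0\wedge a_0\geq0$ everywhere, and $\dot a_0\wedge a_0\geq c_0$ on $B(2)$ for an absolute constant $c_0>0$.
\item[(b)] $|\nabla^ja_0|\leq Ce^{-r}$ for $j=0,1,2$.
\item[(c)] $d_ha_0$ is supported in $\{R-1\leq r\leq R\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $a_0=\rho\chi\,(\cos t\,dx-\sin t\,dy)$, we have $\dot a_0\wedge a_0=\rho^2\chi^2\,dx\wedge dy$, which gives (a). The hyperbolic length of $dz$ is a constant multiple of $1-|z|^2\leq4e^{-r}$. The form $dz$ is harmonic, so by interior estimates on unit disks its covariant derivatives satisfy bounds of the same type. The derivatives of the cutoff functions are bounded independently of $R$, and (b) follows. Part (c) holds because $dz$ is closed.
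\end{proof}

\subsection{Averaging along the leaves}
Let $V(r)=2\pi(\cosh r-1)$ be the area of a hyperbolic disk of radius $r$. For $w\in\HH^2$, use polar coordinates $(r,\theta)$ centered at $w$ to define
\[
\kappa_w=-\left(1-\frac{V(r)}{V(R)}\right)\frac{d\theta}{2\pi}\quad\text{for } r\leq R,\qquad\kappa_w=0\quad\text{for } r\geq R .
\]
For a compactly supported smooth function $f$ on $X$, set
\[
Af(z,t)=\frac1{V(R)}\int_{d(z,w)\leq R}f(w,t)\,\omega_X(w),\qquad Pf(z,t)=\int_{\HH^2}\kappa_w(z)\,f(w,t)\,\omega_X(w).
\]

\begin{lem}\label{average}
The operators $A$ and $P$ commute with $G$, and $Pf$ is a smooth horizontal $1$-form. Moreover:
\begin{enumerate}
\item[(a)] $d_hPf=Af-f$.
\item[(b)] $|Pf|\leq R\sup|f|$ and $|\partial_tPf|\leq R\sup|\dot f|$.
\item[(c)] $Af$ is Lipschitz with constant $C(\sup|f|+\sup|\dot f|)$.
\item[(d)] $P$ maps functions supported in $B(r)$ to forms supported in $B(r+R)$, continuously for the $C^1$ norms.
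\end{enumerate}
\end{lem}

\begin{proof}
Equivariance is clear. As a current, $d\kappa_w$ is the normalized area form of the disk of radius $R$ about $w$ minus the Dirac mass at $w$, and this gives (a). Since $|\kappa_w|\leq1/(2\pi\sinh r)$, the integral of $|\kappa_w(z)|$ over $w$ is at most $R$, which gives (b).

By equivariance, $P$ commutes with the Lie derivatives along the Killing fields of $G$. These span each tangent space, so $Pf$ is smooth, and (b) implies the continuity in (d). Finally, (c) holds because the circumference of the disk of radius $R$ is at most $CV(R)$.
\end{proof}

\section{Random superpositions of wave packets}\label{random}

A \emph{configuration} is a finite family $\gamma_i\in G$, $i\in I$, such that the points $\gamma_i(o)$ are at mutual distance at least $1/2$, and every point of $B(2R)$ is within distance $2$ of one of them. Put $a_i=(\gamma_i)_*a_0$ and $\sigma=R^{-5}$. Given signs $s=(s_i)\in\{\pm1\}^I$, define
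\begin{equation}\label{modelform}
a=\sum_is_ia_i,\qquad f=\dot a\wedge a,\qquad b=Pf,\qquad\alpha_s=dt+\sigma a+\sigma^2b .
\end{equation}

\begin{prop}\label{modelprop}
If $R$ is large enough, the following holds for every configuration. We have $|\alpha_s-dt|\leq R^{-3}$ for all $s$. If the signs are independent and uniform, then with probability at least $1-\exp(-e^{R/2})$,
\begin{equation}\label{good}
\alpha_s\wedge d\alpha_s\geq\frac{c_0}{4}\,\sigma^2\,dt\wedge\omega_X\qquad\text{on } B(2).
\end{equation}
\end{prop}

We use the bounded differences inequality \cite{McD}: if a function $F$ of independent signs changes by at most $c_i$ when the $i$th sign is changed, then
\begin{equation}\label{mcd}
\mathbb{P}\left(|F-\mathbb{E}F|\geq\lambda\right)\leq2\exp\left(-2\lambda^2\Big/\sum_ic_i^2\right).
\end{equation}

\begin{proof}
\emph{Bounds valid for all signs.} Fix a point of $X$. By separation, at most $Ce^m$ of the points $\gamma_i(o)$ lie within vertical distance $3$ and horizontal distance $m$ of it. Summing Lemma \ref{packet}(b) over annuli of width one gives
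\begin{equation}\label{lone}
\sum_i|\nabla^ja_i|\leq CR\qquad(j=0,1,2).
\end{equation}
Together with Lemma \ref{average}(b), this shows that everywhere on $X$
\begin{equation}\label{sizes}
|a|,|\dot a|\leq CR,\qquad|f|,|\dot f|\leq CR^2,\qquad|b|,|\dot b|\leq CR^3 .
\end{equation}
In particular $|\alpha_s-dt|\leq CR^{-4}$, which proves the first assertion.

Let $\eta=\sigma a+\sigma^2b$. By Lemma \ref{average}(a) and (\ref{sizes}),
\begin{align}
d_h\eta+\dot\eta\wedge\eta&=\sigma\,d_ha+\sigma^2Af+\sigma^3(\dot a\wedge b+\dot b\wedge a)+\sigma^4\,\dot b\wedge b\nonumber\\
&\geq\sigma^2\left(Af-R^5|d_ha|-CR^{-1}\right).\label{expansion}
\end{align}
It remains to control $d_ha$ and $Af$. We first do so at one point $\xi\in B(2)$.

\emph{The linear term.} By Lemma \ref{packet}, at most $Ce^R$ of the numbers $d_ha_i(\xi)$ are non-zero, and each has size at most $Ce^{-R}$. The sum of their squares is thus at most $Ce^{-R}$. As $d_ha(\xi)$ has mean zero, (\ref{mcd}) gives
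\begin{equation}\label{linear}
\mathbb{P}\left(|d_ha(\xi)|\geq R^{-7}\right)\leq2\exp\left(-ce^RR^{-14}\right).
\end{equation}
The same count, applied to first derivatives, shows that $d_ha$ is $C$-Lipschitz for all signs.

\emph{The quadratic term.} We have $\mathbb{E}f=\sum_i\dot a_i\wedge a_i$. By Lemma \ref{packet}(a) and the definition of a configuration, this is at least $c_0$ on $B(2R)$. Hence $\mathbb{E}\,Af(\xi)\geq c_0$.

By (\ref{sizes}), changing $s_i$ changes $f$ by at most $CR(|a_i|+|\dot a_i|)$. It therefore changes $Af(\xi)$ by at most
\[
c_i=CR\cdot A\left(|a_i|+|\dot a_i|\right)(\xi).
\]
The integral of $|a_i|+|\dot a_i|$ over any horizontal plane is at most $CR$, so $c_i\leq CR^2e^{-R}$. On the other hand, $\sum_ic_i\leq CR^2$ by (\ref{lone}). Thus $\sum_ic_i^2\leq CR^4e^{-R}$, and
\begin{equation}\label{quadratic}
\mathbb{P}\left(Af(\xi)\leq c_0/2\right)\leq2\exp\left(-ce^RR^{-4}\right).
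\end{equation}
By Lemma \ref{average}(c), the function $Af$ is $CR^2$-Lipschitz for all signs.

\emph{Conclusion.} Apply (\ref{linear}) and (\ref{quadratic}) at the points of an $R^{-7}$-dense subset of $B(2)$ with at most $CR^{21}$ elements. For large $R$, the total probability of failure is at most $\exp(-e^{R/2})$. Outside this event, the Lipschitz bounds give $|d_ha|\leq CR^{-7}$ and $Af\geq c_0/2-CR^{-5}$ on all of $B(2)$. Then (\ref{good}) follows from (\ref{contact}) and (\ref{expansion}).
\end{proof}

\section{Proof of Claim \ref{pair}}\label{proofclaim}

Fix $R$ so large that Proposition \ref{modelprop} and the inequality (\ref{lll}) below hold. Let $(Y,g,\alpha)$ be a closed $\eps$-product. We write $o(1)$ for a quantity which tends to zero with $\eps$, uniformly in $Y$ and in all choices.

\subsection*{Comparing charts}
By path lifting, the image of an injective $\eps$-chart $\phi$ contains the metric ball of radius $1/(2\eps)$ about its center. Shortest paths between points of $\phi(B(20R))$ therefore stay in the image, and on $B(20R)$ the chart changes distances by a factor $1+o(1)$. This is where injectivity is used.

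Let $\phi'$ be a second injective $\eps$-chart whose center is within distance $5R$ of that of $\phi$. Then $\phi^{-1}\phi'$ is defined on $B(10R)$, and it is $o(1)$-close there in $C^3$ to an element of $G$. Indeed, it is an isometry between two metrics which converge smoothly to $g_X$ as $\eps\to0$. Along any sequence it subconverges smoothly on compact sets to an isometry of $X$, and the limit preserves $dt$ and the orientation.

Choose a maximal $1$-separated set $\mathcal{N}\subset Y$, and an injective $\eps$-chart $\phi_p$ centered at each $p\in\mathcal{N}$. The sets $\phi_p(B(2))$ cover $Y$. Let $\mathcal{N}_p$ consist of the points of $\mathcal{N}$ within distance $5R$ of $p$. For $q\in\mathcal{N}_p$, choose $\gamma_{pq}\in G$ which is $o(1)$-close to $\phi_p^{-1}\phi_q$. For small $\eps$, the family $(\gamma_{pq})_{q\in\mathcal{N}_p}$ is a configuration.

\subsection*{Choosing the signs}
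Give the points $q\in\mathcal{N}$ independent uniform signs $s_q$. For $p\in\mathcal{N}$, let $\alpha_s^p$ be the form (\ref{modelform}) associated to the configuration $(\gamma_{pq})_{q\in\mathcal{N}_p}$, and let $E_p$ be the event that it violates (\ref{good}).

The event $E_p$ has probability at most $\exp(-e^{R/2})$, and depends only on the signs in $\mathcal{N}_p$. It is thus independent of the collection of all $E_{p'}$ with $d(p,p')>10R$, and at most $Ce^{11R}$ events lie outside this collection.

The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} concerns finitely many events of probability at most $\pi_0$, each independent of the collection of all but $D$ of the others. It states that if $e\pi_0(D+1)\leq1$, then with positive probability none of them occurs. For large $R$ we have
\begin{equation}\label{lll}
e\cdot\exp(-e^{R/2})\cdot(Ce^{11R}+1)\leq1 .
\end{equation}
We can therefore fix signs for which every $\alpha_s^p$ satisfies (\ref{good}).

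\subsection*{The contact forms}
On $Y$, set $\mathbf{a}=\sum_qs_q(\phi_q)_*a_0$, extending each term by zero. For $q\in\mathcal{N}$, define a function $f_q$ on $X$, supported in $B(R+3)$, by
\[
f_q\,dt\wedge\omega_X=s_q\,dt\wedge\dot a_0\wedge\phi_q^*\mathbf{a}.
\]
Then put
\[
\mathbf{b}=\sum_q(\phi_q)_*Pf_q,\qquad\alpha_+=\alpha+\sigma\mathbf{a}+\sigma^2\mathbf{b}.
\]

We check that $\phi_p^*\alpha_+$ is $o(1)$-close to $\alpha_s^p$ in $C^1(B(2))$. Only points $q$ within distance $2R+6$ of $p$ contribute on $\phi_p(B(2))$, and $f_q$ involves only points within distance $2R+7$ of $q$. All of these lie in $\mathcal{N}_p$. Hence $\phi_p^*(\alpha_+-\alpha)$ is, on $B(2)$, a sum of boundedly many terms built from $a_0$, $P$ and the maps $\phi_p^{-1}\phi_q$ with $q\in\mathcal{N}_p$. By Lemma \ref{average}(d), replacing these maps by the $\gamma_{pq}$ changes the sum by $o(1)$ in $C^1$. After the replacement $\mathbf{a}$ becomes $a$, and by the equivariance of $P$ the form $\mathbf{b}$ becomes
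\[
\sum_qP(s_q\dot a_q\wedge a)=Pf=b .
\]
This proves the assertion.

The lower bound in (\ref{good}) is independent of $\eps$, and the $C^1$ norms of the $\alpha_s^p$ on $B(2)$ are bounded in terms of $R$. So for small $\eps$ the form $\alpha_+$ is a positive contact form, and $|\alpha_+-\alpha|\leq2R^{-3}$.

Composing the charts with a reflection of $\HH^2$ shows that $(-Y,g,\alpha)$ is also an $\eps$-product. The same construction then gives a negative contact form $\alpha_-$ on $Y$ with $|\alpha_--\alpha|\leq2R^{-3}$.

\subsection*{The closed $2$-form}
The Levi-Civita connection induces, by orthogonal projection, a metric connection on the oriented plane bundle $\ker\alpha$. Its curvature is a closed $2$-form, which for $(X,g_X,dt)$ equals $-\omega_X$. Let $\omega$ be minus this curvature. In each chart $\omega$ is $o(1)$-close to $\omega_X$, and therefore $\alpha_\pm\wedge\omega>0$. This completes the proof of Claim \ref{pair}.\qed

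\section{Almost harmonic forms on hyperbolic manifolds}\label{harmonic}

To prove Theorem \ref{forms} we change the metric, uniformizing along $\ker\alpha$ and stretching in the transverse direction. We first do this for exactly harmonic forms on $\HH^3$. In this section constants may depend on $K$, and $g$ denotes the hyperbolic metric.

\subsection{Uniformizing the level sets}
Let $\mathcal{H}$ be the set of closed and coclosed $1$-forms $\beta$ on $\HH^3$ with $1\leq|\beta|\leq K$. It is invariant under isometries, and it is compact in $C^\infty_{\mathrm{loc}}$ by elliptic regularity.

Write $\beta=du$. The vector field $\nabla u/|\nabla u|^2$ is bounded, so its flow $\Phi$ is complete and identifies $\HH^3$ with $L\times\R$ for any level set $L$ of $u$. Thus $L$ is a plane. It is complete and has bounded geometry of all orders, uniformly over $\mathcal{H}$.

\begin{lem}\label{uniformize}
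For $\beta\in\mathcal{H}$ there is a unique function $\varphi_\beta$ on $\HH^3$ such that $e^{2\varphi_\beta}g$ restricts to a complete metric of curvature $-1$ on each level set. This function and all its derivatives along the level sets are uniformly bounded, and are continuous on $\mathcal{H}\times\HH^3$.
\end{lem}

This is a version of Candel's uniformization theorem \cite{Can}; we include a proof.

\begin{proof}
The $2$-form $\ast\beta$ is closed and bounded by $K$. Contracting along the geodesics from a point gives a primitive which is also bounded by $K$, since $\int_0^r\sinh\leq\sinh r$. On a level set $L$, the form $\ast\beta$ is $|\beta|$ times the area form. For compactly supported $h$, Stokes' theorem gives $\int_Lh^2\leq2K\int_L|h||dh|$, so
\[
\int_Lh^2\leq4K^2\int_L|dh|^2 .
\]
Hence every compact subset of $L$ has conformal capacity at least its area divided by $4K^2$. In particular $L$ is conformal to the unit disk $\mathbb{D}$, which gives the existence and uniqueness of $\varphi_\beta$.

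Given $\xi\in L$, let $F:L\to\mathbb{D}$ be a conformal isomorphism with $F(\xi)=0$. By bounded geometry, there is a uniformly bi-Lipschitz conformal embedding $\iota$ of the Euclidean disk $\mathbb{D}$ in $L$ with $\iota(0)=\xi$. Put $\ell=|(F\iota)'(0)|$. The Schwarz lemma gives $\ell\leq1$. By Koebe's growth theorem, $F\iota$ maps the disk of radius $1/2$ into the disk of radius $2\ell$, whose capacity in $\mathbb{D}$ tends to zero with $\ell$. So $\ell$ is bounded below, and $\varphi_\beta$ is uniformly bounded.

On $L$ we have $\Delta\varphi_\beta=K_L+e^{2\varphi_\beta}$, where $K_L$ is the Gaussian curvature and $\Delta=\mathrm{div}\,\mathrm{grad}$. Elliptic regularity bounds all derivatives along $L$. Finally, suppose that $(\beta_n,\xi_n)\to(\beta,\xi)$. The level sets through $\xi_n$ converge smoothly on compact sets to the level set through $\xi$. Any limit of the functions $\varphi_{\beta_n}$ on them is a bounded solution of the limiting equation, so it equals $\varphi_\beta$ by uniqueness.
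\end{proof}

The function $\varphi_\beta$ need not be smooth in the transverse direction. Let $m_\tau$ be a standard mollifier supported in $[-\tau,\tau]$, and set
\[
\varphi_\beta^\tau=\int\varphi_\beta\circ\Phi_u\,m_\tau(u)\,du .
\]
The flow $\Phi$ permutes the level sets. By Lemma \ref{uniformize}, the assignment $\beta\mapsto\varphi^\tau_\beta$ is therefore a continuous equivariant map $\mathcal{H}\to C^\infty_{\mathrm{loc}}(\HH^3)$. Moreover $\varphi^\tau_\beta\to\varphi_\beta$ as $\tau\to0$, with all derivatives along the level sets, and the convergence is uniform because $\mathcal{H}$ is compact and invariant.

\subsection{Stretching}
For a nowhere vanishing $1$-form $\beta$, a function $\varphi$ and a number $k>0$, consider the metric
\[
g(\beta,\varphi,k)=e^{2\varphi}\left(g-\frac{\beta^2}{|\beta|^2}\right)+k^2\beta^2 .
\]
Let $\beta\in\mathcal{H}$ and $\xi\in\HH^3$. With $F$ as above, suitably oriented, the map $\phi(z,t)=\Phi_{t/k}(F^{-1}(z))$ is an orientation-preserving diffeomorphism from $X$ to $\HH^3$, and
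\[
\phi^*(k\beta)=dt,\qquad\phi^*g(\beta,\varphi^\tau_\beta,k)=h_{t/k}+dt^2 .
\]
Here $h_u$ is a smooth family of metrics on $\HH^2$ which does not depend on $k$, and $h_0$ is $e^{2(\varphi^\tau_\beta-\varphi_\beta)}$ times the hyperbolic metric. For fixed $\tau$, all derivatives of the family are uniformly bounded for $|u|\leq1$. So we can fix first $\tau$ small and then $k$ large such that, for all $\beta$ and $\xi$, the map $\phi$ restricts to an $(\eps_0/2)$-chart. Its image lies within a bounded hyperbolic distance of $\xi$.

\begin{proof}[Proof of Theorem \ref{forms}]
We now write $o(1)$ for quantities which tend to zero with $\delta$. The elliptic estimate for $d+d^*$ bounds $\alpha$ in $W^{1,4}$, hence in $C^{1/4}$, on unit balls. As $\delta\to0$, any sequence of lifts of such forms to $\HH^3$ therefore subconverges locally uniformly to an element of $\mathcal{H}$.

Choose a maximal $1$-separated set $\{p_i\}\subset Y$. For each $i$, we can identify a large ball about $p_i$ with a ball in $\HH^3$ and find $\beta_i\in\mathcal{H}$ with $|\beta_i-\alpha|=o(1)$ on it. The radii of these balls can be taken to tend to infinity as $\delta\to0$. Let $\theta_i$ be a partition of unity, subordinate to the balls of radius $2$ about the $p_i$, with uniformly bounded derivatives. Put
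\[
\hat\alpha=\sum_i\theta_i\beta_i,\qquad\hat\varphi=\sum_i\theta_i\varphi^\tau_{\beta_i}.
\]

If $p_i$ and $p_j$ are a bounded distance apart, then $\beta_i-\beta_j$ is $o(1)$ on every ball of fixed radius about $p_i$. As it is harmonic, so are all its derivatives. By uniform continuity on $\mathcal{H}$, the same holds for $\varphi^\tau_{\beta_i}-\varphi^\tau_{\beta_j}$. Thus $(\hat\alpha,\hat\varphi)$ is $o(1)$-close to $(\beta_i,\varphi^\tau_{\beta_i})$, in any fixed $C^m$ norm, on any ball of fixed radius about $p_i$.

For small $\delta$, the charts constructed above are then injective $\eps_0$-charts for $\left(Y,\,g(\hat\alpha,\hat\varphi,k),\,k\hat\alpha\right)$. Theorem \ref{local} applies.
\end{proof}

\section{Covers of hyperbolic $L$-spaces}\label{fillings}

Theorem \ref{covers} is a special case of a statement about Dehn fillings, in which the fiber may have any genus.

\begin{thm}\label{filling}
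Let $M$ be an oriented cusped hyperbolic three-manifold of finite volume which fibers over the circle, and let $\lambda=(\lambda_1,\dots,\lambda_n)$ be the boundary slopes of the fiber. There is a neighborhood $U$ of $\lambda$ in $(\R P^1)^n$ with the following property. If $\nu\in U$ is rational and $\nu_i\neq\lambda_i$ for all $i$, then the filling $M(\nu)$ is hyperbolic, and every finite cover of $M(\nu)$ with sufficiently large injectivity radius admits a coorientable taut foliation.
\end{thm}

\begin{proof}
\emph{A metric on $M$.} Let $S$ be the fiber, and let $h_0$ be a complete hyperbolic metric of finite area on $S$. Isotope the monodromy $\psi$ to be an isometry on a union of small horocusps. Up to isotopies fixing these cusps, a complete hyperbolic metric which agrees with $h_0$ on them is given by a point of Teichm\"uller space and one real twist parameter for each cusp. Such metrics therefore form a connected space, and we can choose a smooth family $h_u$ of them with $h_{u+1}=\psi^*h_u$.

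For $T>0$, the metric $g_T=h_{t/T}+dt^2$ and the form $dt$ descend from $S\times\R$ to $M$. The family $h_u$ varies only on a compact part of $S$. So we can fix $T$ so large that each point of $(M,g_T,dt)$ is the center of an $(\eps_0/2)$-chart which lifts injectively to the universal cover $\widetilde S\times\R$.

Each end of $M$ has the form $(\R^2/\Lambda)\times[0,\infty)$, where $\Lambda$ is a lattice of translations. In coordinates $(x,t,y)$,
\[
g_T=dy^2+e^{-2y}dx^2+dt^2,
\]
and the slope of the fiber is the direction of the $x$-axis. Let $N=10/\eps_0$, and write $M_N$ for the compact part of $M$ obtained by removing the sets $\{y>N\}$.

\emph{Filling an end.} Represent the filling slope by a primitive vector $(\ell,m)\in\Lambda$ with $\ell>0$. As $\nu$ tends to $\lambda$ with $\nu_i\neq\lambda_i$, we have $\ell\to\infty$ and $m/\ell\to0$. Let $D\subset\HH^2$ be the disk of circumference $\ell$, with radius $r_0$ and polar coordinates $(r,\theta)$. The formulas
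\[
r=r_0-y,\qquad\theta=\frac{2\pi x}{\ell},\qquad t'=t-\frac m\ell x
\]
identify $(\R^2/\Z(\ell,m))\times[0,r_0)$ with the complement of the axis in $D\times\R$. The group $\Lambda/\Z(\ell,m)$ acts on $D\times\R$ by screw motions, and the quotient is the filling solid torus $W$. Its product metric and vertical form are
\[
dy^2+\frac{\sinh^2(r_0-y)}{\sinh^2r_0}\,dx^2+\left(dt-\frac m\ell dx\right)^2\qquad\text{and}\qquad dt-\frac m\ell dx .
\]
On $\{0\leq y\leq N\}$ these converge smoothly to $g_T$ and $dt$ as $\nu\to\lambda$. Interpolating with a fixed cutoff function over $\{0\leq y\leq1\}$ in each end, we obtain a metric $g$ and a form $\alpha$ on $M(\nu)$.

\emph{Charts in the universal cover.} Let $\nu$ be close to $\lambda$. By Thurston's hyperbolic Dehn surgery theorem \cite{Thu}, $M(\nu)$ is hyperbolic and the cores of the solid tori have infinite order in $\pi_1M(\nu)$. The holonomy representations converge to that of $M$, so any given non-trivial element of $\pi_1M$ survives in $\pi_1M(\nu)$ once $\nu$ is close enough.

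For a point of $M_{N/2}$, restrict the chart chosen above to $B(1/\eps_0)$. Its image lies in $M_N$, so it is an $\eps_0$-chart for $(g,\alpha)$. Suppose that its lift to the universal cover of $M(\nu)$ is not injective. Then some loop in $M_N$ of $g_T$-length at most $4/\eps_0$ is essential in $M$ and trivial in $M(\nu)$. Such loops represent finitely many conjugacy classes of $\pi_1M$, so this does not happen for $\nu$ close to $\lambda$.

For any other point, the ball of radius $1/\eps_0$ stays in the part of a solid torus $W$ on which the structure is exactly a product. The corresponding chart lifts injectively, because $\pi_1W$ injects in $\pi_1M(\nu)$.

\emph{Finite covers.} Fix such a $\nu$. The metric $g$ and the hyperbolic metric on the closed manifold $M(\nu)$ are bi-Lipschitz, so the images of the lifted charts have bounded hyperbolic diameter. They embed in every finite cover whose injectivity radius exceeds this bound. Such a cover is an $\eps_0$-product, and Theorem \ref{local} applies.
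\end{proof}

\begin{proof}[Proof of Theorem \ref{covers}]
There are hyperbolic knots in $S^1\times S^2$ which are closed spherical braids and have a non-trivial lens space surgery \cite{BBL}. Let $M$ be the complement of one of them. It fibers with planar fiber, and the slope $\lambda$ of the fiber is the meridian of the knot. If a knot in $S^1\times S^2$ has one $L$-space surgery, then all its non-trivial surgeries are $L$-spaces (\cite[\S7]{RR}; see also \cite{Gil}). Hence all the fillings in Theorem \ref{filling} are $L$-spaces. There are infinitely many distinct ones, since the orders of their first homology groups are unbounded.

For the last assertion, write $\pi_1Y\subset\mathrm{SL}_2(\mathcal{O})$, where $\mathcal{O}$ is obtained from the integers of a number field by inverting finitely many primes. A non-trivial $\gamma\in\pi_1Y$ has $\mathrm{tr}\,\gamma\neq2$, so $\mathrm{tr}\,\gamma-2$ lies in only finitely many ideals of $\mathcal{O}$. There are finitely many conjugacy classes of bounded translation length. Hence the injectivity radius of the principal congruence cover of level $\mathfrak{a}$ tends to infinity with the norm of $\mathfrak{a}$. The same argument applies to the subgroups $\Gamma_1(\mathfrak{a})$ of matrices which are upper triangular and unipotent modulo $\mathfrak{a}$.
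\end{proof}

\begin{remark}
Injectivity of the charts cannot be dropped from Theorem \ref{local}. The proof of Theorem \ref{filling} works with any $\eps$ in place of $\eps_0$, and shows that there are $L$-spaces in which every point is the center of an immersed $\eps$-chart.
\end{remark}

\begin{remark}
Nor can $\HH^2$ be replaced by the Euclidean plane. A Nil manifold which is Seifert fibered over $S^2(3,3,3)$ is an $L$-space \cite{BGW}. Scale the base by a large factor $L$ and the fibers by $\sqrt L$. The unit connection form then has $|d\alpha|=O(L^{-3/2})$, and the manifold is arbitrarily close to $\R^2\times\R$ on arbitrarily large embedded balls.
\end{remark}

\end{document}
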